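# Sums of two smooth numbers and the Goldbach problem for the Liouville function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Erdős's conjecture that every large integer $N$ is a sum of two $N^{o(1)}$-smooth numbers, and the conjecture of Corrádi and Kátai that $\sum_{n<N}\lambda(n)\lambda(N-n)=o(N)$. The proofs need a thin zero-free region for Dirichlet $L$-functions, which we take from OpenAI's recent zero-free half-plane.

## 1. Introduction

Let $P^+(n)$ be the largest prime factor of $n$, let $\rho$ be Dickman's function, and let $\lambda$ be Liouville's function.

**Previous results.** Erdős conjectured that, for each $\beta>0$, every large $N$ is a sum of two $N^\beta$-smooth positive integers. Balog [1] proved this for $\beta>4/(9\sqrt e)=0.269\ldots$. The record, due to Jain [6], is $\beta>103/(256\sqrt e)=0.244\ldots$, with one summand even $(\log N)^{O(1)}$-smooth.

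Corrádi and Kátai [2] conjectured in 1969 that $\sum_{n<N}\lambda(n)\lambda(N-n)=o(N)$. Mangerel [12] showed that the sum has absolute value less than $N-1$ for all large $N$. The conjecture is known outside a set of $O_A(X/\log^AX)$ integers $N\le X$; see [8].

For a fixed shift, OpenAI [17, 18] recently proved the two-point Chowla conjecture and the independence of $P^+(n)$ and $P^+(n+1)$. Lichtman [9] improved the saving in the former to $(\log X)^{1-\varepsilon}$. In the two problems above, the shift is as large as the range of summation and may be divisible by all small primes.

**New results.** Throughout, $c_0$ is a positive absolute constant that may change from line to line.

**Theorem 1.** For fixed $u,u'>1$ and all large $N$,
$$\#\{n<N: P^+(n)\le N^{1/u},\ P^+(N-n)\le N^{1/u'}\}=\rho(u)\rho(u')N+O\big(Ne^{-c_0\sqrt{\log\log N}}\big).$$

**Theorem 2.** We have
$$\sum_{n<N}\lambda(n)\lambda(N-n)\ll\frac N{(\log N)^{c_0}},\qquad \max_{1\le h\le X}\Big|\sum_{n\le X}\lambda(n)\lambda(n+h)\Big|\ll\frac X{(\log X)^{c_0}}.$$

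Besides standard tools, these theorems use one recent result, which we quote from the preprint [16] and do not reprove.

**(Q)** *No Dirichlet $L$-function has a zero with $\Re s>7/8$.*

Some strong input is unavoidable. If $p=a+b$ is a prime congruent to $3$ modulo $4$, then $a$ or $b$ is a quadratic nonresidue, so Theorem 1 implies Vinogradov's conjecture for such $p$. We use only a weak consequence of (Q), and obtain the following without it.

**Theorem 3** (independent of (Q)). For all but $\exp(O((\log\log X)^8))$ primes $N\le X$, the formula of Theorem 1 holds and $\sum_{n<N}\lambda(n)\lambda(N-n)\ll Ne^{-c_0\sqrt{\log\log N}}$.

**Method.** Proposition A reduces a correlation with an arbitrary shift $h$ to averages over short progressions of modulus $qh$. The reduction can lose more than any power of $\log X$.

Proposition B recovers this loss using Menon's key idea [14]. In the Matomäki–Radziwiłł method [13], he extends the last prime range to the full length of the sum. The sieve error then counts only very smooth numbers, and the resulting long prime sums are decomposed by a combinatorial identity. We carry this out in the setting of progressions introduced in [7]. This is what makes a zero-free region of width $(\log\log X)^8/\log X$ sufficient.

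The plan of Proposition A is to amplify by nearby divisors, apply Cauchy–Schwarz, and view the result as a graph with independent vertex labels. I owe this plan to my recollection of [18], but use no result of that paper. Here the graph is controlled by Rudelson's inequality [19] and transferred to the integers by traces, as in [4]. This permits progressions much longer than any power of $\log X$, which lets us treat every $h$.

## 2. Reduction to two propositions

Let $X$ be large, let $1\le h\le X$ be an integer, and put $\mathscr L=\log\log X$. Fix a sufficiently small absolute $\varepsilon>0$. Constants in exponents $O(\varepsilon)$ do not depend on $\varepsilon$. Let $L$ be an integer with
$$\exp(\mathscr L^{1/3})\le L\le(\log X)^{1/5}.$$
With $C_0$ a large absolute constant, put
$$J=\lceil\log L\rceil,\quad \tau=\lfloor L^\varepsilon\rfloor,\quad T=e^\tau,\quad M=\lceil6T\rceil,\quad H=\lfloor\sqrt T\rfloor,$$
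$$W=e^{C_0J^2},\qquad Z=e^{\mathscr L^3},\qquad z=\exp(L^{3\varepsilon}/(2J)).$$
Note that $\tau$ exceeds every fixed power of $\mathscr L$. Define
$$a(p)=\lceil J\log p\rceil,\qquad \mathcal P=\{p\nmid h: L^{3\varepsilon}<a(p)\le L\}\subset(z,e^{L/J}].$$
Let $v(n)$ be the product of the primes of $\mathcal P$ that divide $n$. For $F:\mathbb Z\to[-1,1]$ set
$$\mathcal V(F)=\max_{q\le W}\ \max_{A}\ \frac1{TX}\sum_{|m|\le20TX}\Big|\frac1H\sum_{l=1}^HF(m+lqh)A(v(m+lqh))\Big|,$$
where $A$ runs over all complex functions with $|A|\le1$.

**Proposition A.** Let $F,G:\mathbb Z\to[-1,1]$ and $\eta\in\{\pm1\}$ satisfy $F(pn)=\eta F(n)$ and $G(pn)=\eta G(n)$ for all $p\in\mathcal P$ and $n\in\mathbb Z$. For every interval $I\subset[-X,X]$,
$$\Big|\frac1X\sum_{n\in I}F(n)G(n+h)\Big|^2\ll L^{-c_0}+W^5\mathcal V(F).$$

Let $\mathcal S$ be the set of nonzero integers with a prime factor in $(e^{\sqrt\tau},T^{1/4}]$. The following hypothesis is implied by (Q).

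**(ZF)** *For $q\le W$, no Dirichlet $L$-function modulo $qh$ has a zero with $\Re s>1-\mathscr L^8/\log X$ and $|\Im s|\le X^2$.*

**Proposition B.** Assume (ZF). Let $F(n)=f(|n|)$ for $n\in\mathcal S$, and $F(n)=0$ otherwise.

1. If $f=\lambda$, then $\mathcal V(F)\ll1/Z$.
2. If $f(n)=1_{P^+(n)\le X^{1/u}}-\rho(u)$ with $u>1$ fixed, then $\mathcal V(F)\ll_u L^5/\log X$.

*Proof of Theorems 1–3.* Take $F$ as in Proposition B. Take $G(n)=\lambda(|n|)$ in the first case and $G(n)=1_{P^+(|n|)\le X^{1/u'}}$ in the second, with $G(0)=0$. Proposition A applies, with $\eta=-1$ and $\eta=1$ respectively. By the sieve, only $O(X\tau^{-1/2})$ integers in $[-X,X]$ lie outside $\mathcal S$. Hence
$$\Big|\frac1X\sum_{0\ne n\in I}f(|n|)G(n+h)\Big|^2\ll L^{-c_0}+W^5\mathcal V(F).$$
For the Goldbach sums, take $X=h=N$ and $I=(-N,0)$. For the second sum in Theorem 2, take $I=[1,X]$.

Theorem 2 follows with $L=\lfloor(\log X)^{1/5}\rfloor$, since $W=Z^{o(1)}$.

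For Theorem 1, take $L=\lfloor\exp(c_1\sqrt{\mathscr L})\rfloor$, with $c_1$ so small that $W^5L^5\le\sqrt{\log X}$. Then use $\sum_{0<n<N}G(n)=\rho(u')N+O(N/\log N)$.

For Theorem 3, use this second choice of $L$ in both cases. Suppose that (ZF), with both parameters equal to $N$, fails for a prime $N\in(X/2,X]$. Then some primitive character has conductor dividing $qN$ with $q\le\log X$, and has a zero with $\Re s>1-2\mathscr L^8/\log X$ and $|\Im s|\le X^2$. By Siegel's theorem and the Vinogradov–Korobov region, its conductor exceeds $\log X$ and is therefore divisible by $N$.

The primitive characters of conductor at most $Q$ have in total $Q^{O(1-\sigma)}(\log Q)^{O(1)}$ zeros with $\Re s\ge\sigma$ and $|\Im s|\le Q$ [15, Chapter 12]. So there are $\exp(O(\mathscr L^8))$ possible conductors, each accounting for $O(1)$ primes $N$. Summing over dyadic ranges finishes the proof. ∎

## 3. Random labels

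A *label* is a squarefree product of primes of $\mathcal P$. We extend $a(\cdot)$ additively to labels. A *random label* contains each $p\in\mathcal P$ independently with probability $1/p$. The prime number theorem gives
$$\sum_{p\in\mathcal P,\ a(p)=a}\frac1p=\frac{1+O(L^{-\varepsilon})}a\qquad(L^{3\varepsilon}<a\le L),\tag{1}$$
since the omitted primes dividing $h$ contribute $O(z^{-1}\log X)$.

Put
$$\kappa=\log2,\qquad\delta=\frac{1-\kappa}2,\qquad\theta=\kappa-4\delta=3\log2-2>0.$$
The positivity of $\theta$ is the source of the saving in Proposition A.

Call a label *light* if it has at most $(\frac12+\varepsilon)J$ prime factors. A light label is at most $e^L$, and a product of two coprime light labels has at most $L$ divisors. A pair $(c,b)$ of light labels is *matched* if
$$a(b)=a(c)+J\tau,\qquad a(c)\ge L^{1-\varepsilon}.$$
In that case $T/e\le b/c\le eT$ and $c\ge\exp(L^{1-2\varepsilon})$.

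For $1\le j\le3T$, a *$j$-link* from a label $v$ to a label $v'$ is a triple $(c,b_1,b_2)$ such that

- $(c,b_1)$ and $(c,b_2)$ are matched, and $b_2-b_1=jc$;
- $b_2\mid v$ and $b_1\mid v'$, and both $v/b_2$ and $v'/b_1$ are light.

There are at most $L^2$ such links.

For $x\in\mathbb Z$ and $1\le i\le M$, put $v_i=v(x+ih)$. These labels are pairwise coprime. Given an $(i'-i)$-link from $v_i$ to $v_{i'}$, the number
$$\ell(x)=c(x+ih)+hb_2=c(x+i'h)+hb_1\tag{2}$$
is divisible by $b_1b_2$. We attach to the link the label $\sigma=v(\ell(x))/(b_1b_2)$. If the link is unique, we write $\sigma_{ii'}$ for this label. In the *independent model*, all $v_i$ and $\sigma_{ii'}$ are instead independent random labels.

**Lemma 1.** Let $x$ be a uniformly random integer from an interval of length at least $X^{1/2}$. Let $\mathcal A\subset\{1,\dots,M\}$, and let $\mathcal B$ be a set of pairs $(i,i')\in\mathcal A^2$ with $1\le i'-i\le3T$. Suppose $|\mathcal A|+|\mathcal B|\le L^{2\varepsilon}$. Record $v_i$ for $i\in\mathcal A$, and $\sigma_{ii'}$ for those pairs in $\mathcal B$ that have exactly one link. The law of this record is within $z^{-1/2}$, in total variation, of its law in the independent model.

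*Proof.* Values of the $v_i$ determine the uniquely linked pairs $\mathbf e$ and their linear forms $\ell_{\mathbf e}$ from (2). Write $\ell_{\mathbf e}(-ih)=hd_{\mathbf e,i}$. At the two endpoints of $\mathbf e$, the number $d_{\mathbf e,i}$ equals $b_2$ and $b_1$.

If the labels at these endpoints are coprime, then $(b_2,c)=1$. Since $c>1$, every $d_{\mathbf e,i}$ is then a nonzero integer, coprime to $c$, of size $e^{O(L)}$.

In the model, the following hold with probability $1-L^{O(1)}/z$:

1. The recorded labels are pairwise coprime, and each has at most $L$ prime factors.
2. $(v_i,d_{\mathbf e,i})=1$ whenever $i$ is not an endpoint of $\mathbf e$.

For the second property, note that such a $v_i$ is independent of $d_{\mathbf e,i}$.

Given these properties, no two of the forms $x+ih$ and $\ell_{\mathbf e}$ are proportional. Indeed, proportional forms $\ell_{\mathbf e},\ell_{\mathbf e'}$ would be equal, because they are primitive. Property 2 would then fail at an endpoint of $\mathbf e'$ outside $\mathbf e$.

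Each pairwise resultant is thus $h$ times a nonzero integer of size $e^{O(L)}$. So only $L^{O(1)}$ primes of $\mathcal P$ divide a resultant or a leading coefficient. Call these primes bad. With probability $1-L^{O(1)}/z$ we also have:

3. No recorded $\sigma_{\mathbf e}$ has a bad prime factor.

Fix a record with properties 1–3. Let $\nu$ be the number of its labels and $D$ their product. An integer $x$ produces this record exactly when it lies in one specified class modulo each $p\mid D$, and avoids the $\nu_p$ roots of the forms modulo every other $p\in\mathcal P$. Here $\nu_p\le\nu$, with equality unless $p$ is bad. These $x$ have density
$$\frac1D\prod_{p\in\mathcal P,\ p\nmid D}\Big(1-\frac{\nu_p}p\Big).$$
This is at least $e^{-L^3}$, and equals the model probability times $1+O(L^{O(1)}/z)$.

Truncate inclusion–exclusion at orders $r=L^3$ and $r+1$. The proportion of such $x$ in our interval differs from the density by
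$$\ll\frac{(\nu\sum_{p\in\mathcal P}1/p)^r}{r!}+\frac{(1+\nu e^L)^{r+1}}{X^{1/2}}\ll e^{-2L^3}.$$
Summing over the records with properties 1–3 proves the lemma. ∎

Let $R(v,v')$ be the number of matched pairs $(c,b)$ with $c\mid v$ and $b\mid v'$ for which $v/c$ and $v'/b$ are light. The next lemma is in the spirit of Maier and Tenenbaum [11].

**Lemma 2.** For independent random labels $v,v'$, with probability $1-O(L^{-c_0})$,
$$R(v,v')\ge R_0:=L^{2\kappa-1-10\varepsilon}.$$

*Proof.* Let $\mathcal F_k$ record the prime factors of $v$ and $v'$ with $a(p)\le e^k$. Select each of them with probability $1/2$, forming $c\mid v$ and $b\mid v'$. Let $\mu_k$ be the resulting law of $a(b)-a(c)$. Put
$$\Phi_k=e^{k/2}\|\mu_k\|_2+e^{-k}\sum a(p),$$
where the sum is over the recorded prime factors of both labels.

*A drift inequality.* Suppose $L^{3\varepsilon}\le e^k\le L/e$. If $\nu$ new primes appear at step $k+1$, then $\mu_{k+1}$ is an average of $2^\nu$ translates of $\mu_k$. The diagonal terms in $\|\mu_{k+1}\|_2^2$ total $2^{-\nu}\|\mu_k\|_2^2$.

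The other terms have conditional expectation $O(e^{-k})$. To see this, take a union bound over a new prime $p$ selected in just one of the two translates, and fix the other new primes. Inserting $p$ multiplies the probability of the configuration by $1/(p-1)$. Now sum over $p$, using (1) and $\sum_{a\in\mathbb Z}\langle\mu_k(\cdot-a),\mu_k\rangle=1$.

By (1), $e^{1/2}\,\mathbb E\,2^{-\nu/2}\le\exp(\sqrt2-\frac32+o(1))<0.95$. It follows that $\mathbb E(\Phi_{k+1}\mid\mathcal F_k)\le0.95\,\Phi_k+O(1)$. Iterating gives
$$\mathbb E(\Phi_{k+r}\mid\mathcal F_k)\le0.95^r\Phi_k+C\qquad(e^{k+r}\le L),\tag{3}$$
with an absolute $C\ge1$. At $k=\lceil3\varepsilon\log L\rceil$ we have $\mathbb E\Phi_k\ll L^{3\varepsilon/2}$. Hence $\mathbb E\Phi_K\ll1$ at $K=\lceil(1-\varepsilon)\log L\rceil$.

*One trial.* Put $B=40C$ and fix an integer $r$ with $e^r\ge B+4$. Suppose that $k\ge K$, $e^{k+r}\le L$ and $\Phi_k\le B$.

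Let $\mu_k'\le\mu_k$ be the contribution of *balanced* selections. These are the selections that split the $n$ recorded primes of each label into two parts whose sizes differ by at most $2\sqrt n$. By Chebyshev's inequality, $\mu'_k$ has mass at least $1/2$. It is supported in $[-Be^k,Be^k]$. Therefore
$$\mathcal G=\{y:\mu'_k(y)\ge e^{-k}/(12B)\}$$
has mass at least $1/4$. Cauchy–Schwarz gives $|\mathcal G|\ge e^k/(16B^2)$.

Say that trial $k$ *succeeds* if $\Phi_k\le B$ and there are primes $p\mid v$ and $p'\mid v'$ with
$$a(p),a(p')\in(e^k,e^{k+r}],\qquad J\tau+a(p)-a(p')\in\mathcal G.$$
There are $\gg e^{2k}$ suitable pairs of values $(a(p),a(p'))$. For each pair, with probability $\gg e^{-2k}$ each label has exactly one prime in this range and these primes have the given values. So, when $\Phi_k\le B$, the conditional probability of success is at least an absolute $\gamma>0$.

*Many trials.* With $D=2C/\gamma$, inequality (3) gives
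$$\mathbb E\big((D+\Phi_{k+r})1_{\text{trial }k\text{ fails}}\mid\mathcal F_k\big)\le\begin{cases}(1-\gamma/2)D+0.95\,\Phi_k,&\Phi_k\le B,\\ D+0.975\,\Phi_k,&\Phi_k>B.\end{cases}$$
Both bounds are at most $(1-c_0)(D+\Phi_k)$. Iterating over $k=K,K+r,\dots$, we find that all trials fail with probability $O(L^{-c_0})$.

By Chernoff's bound, outside an event of probability $O(L^{-c_0})$, each label has between $(1-5\varepsilon)\log L$ and $(1-3\varepsilon)\log L$ primes with $a(p)\le e^K$, and at most $2\varepsilon\log L$ other primes. Then every balanced selection, with $p$ and $p'$ adjoined, gives light divisors with light cofactors. A successful trial therefore yields at least $2^{(2-10\varepsilon)\log L}/(12BL)\ge R_0$ pairs. ∎

**Lemma 3.**

(a) A random label is light with probability $\ll L^{-\delta+O(\varepsilon)}$.

(b) There are $\ll L^{\kappa+O(\varepsilon)}X/T$ pairs $(c,s)$ with $s\in\mathbb Z$, $|s|\le6X/(Tc)$, and $c,v(s)$ light labels.

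(c) If one of $v,v'$ is fixed and the other is random, then
$$\sum_{j\le3T}\mathbb P(\text{there is a }j\text{-link})\ll L^{\kappa-3\delta+O(\varepsilon)},$$
$$\sum_{j\le3T}\mathbb P(\text{there are at least two }j\text{-links})\ll L^{-10}.$$

*Proof.* We use $1_{v\text{ light}}\ll L^{\kappa/2+\varepsilon}2^{-\omega(v)}$. Together with (1), this gives (a) and
$$\sum_{c\text{ light}}1/c\ll L^{1-\delta+O(\varepsilon)}.$$

The quantity $2^{-\omega(v(n))}$ is the probability that $n$ is coprime to a uniformly random subset of $\mathcal P$. Apply the standard upper bound sieve to each such subset, using only primes with $a(p)\le L^{1-2\varepsilon}$, and average. On any interval of length $\gg\exp(L^{1-2\varepsilon})$, we find that $v(n)$ is light for a proportion $\ll L^{-\delta+O(\varepsilon)}$ of the integers $n$. This gives (b).

Now use two independent subsets. For a light label $b$ and $1\le j\le3T$, the forms $n$ and $b\pm jn$ have distinct roots modulo each $p\in\mathcal P$ not dividing $b$. So $v(n)$ and $v(b\pm jn)$ are both light for a proportion $\ll L^{-2\delta+O(\varepsilon)}$.

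For (c), fix $v$; the other case is symmetric. There are $\ll L^{\kappa+O(\varepsilon)}$ choices of $b_2$. Given $b_2$ and $j$, there are $\ll L^{-2\delta+O(\varepsilon)}b_2/T$ choices of $c$. For each, $b_1=b_2-jc\asymp b_2$ divides $v'$ with light cofactor with probability $\ll L^{-\delta+O(\varepsilon)}/b_2$. So each $j$ contributes $\ll L^{\kappa-3\delta+O(\varepsilon)}/T$, which proves the first bound.

Consider two distinct $j$-links $(c,b_1,b_2)$ and $(c',b_1',b_2')$. If $b_1=b_1'$, then $j$ divides one of at most $L^2$ nonzero integers $d=b_2-b_2'$, each with $|d|\le e^L$. The number of divisors $j\le3T$ of such a $d$ is at most
$$(3T)^{1-1/J}\prod_{p\mid d}(1-p^{-1+1/J})^{-1}\ll Te^{-\tau/J}J^{O(1)}.$$
This case contributes $L^{O(1)}e^{-\tau/J}$.

Otherwise we may assume that $b_1'=gp$ for a prime $p\nmid b_1$. Then
$$\mathbb P(b_1\mid v',\ b_1'\mid v')=\frac1{b_1}\cdot\frac{(b_1,g)}g\cdot\frac1p.$$
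Given $j,b_2,b_2',g$, the congruence $gp\equiv b_2'\pmod j$ fixes $p$ modulo $j$, so $\sum_p1/p\ll L/j$. Also $\sum_g(b_1,g)/g\ll L^2$ and $\sum_{b_1}1/b_1\ll1/T$. This case contributes $L^{O(1)}/T$. ∎

## 4. A random matrix lemma

Write $\|\cdot\|_k$ for the $L^k$ norm of a random variable, and put $k=\lceil\log M\rceil$.

**Lemma 4.** Let $\mathcal I,\mathcal I'$ be disjoint subsets of $\{1,\dots,M\}$. In the independent model, let $E=(E_{ii'})$ be a real $\mathcal I\times\mathcal I'$ matrix in which $E_{ii'}$ is a function of $(v_i,v_{i'},\sigma_{ii'})$. Suppose that always
$$E_{ii'}^2\le\beta,\qquad\sum_{i'}\mathbb E(E_{ii'}^2\mid v_i)\le\beta,\qquad\sum_i\mathbb E(E_{ii'}^2\mid v_{i'})\le\beta.\tag{4}$$
Suppose also that
$$\Big|\sum_{i,i'}\mathbb E\,E_{ii'}u_i(v_i)u'_{i'}(v_{i'})\Big|\le\sqrt\beta\quad\text{whenever}\quad\sum_i\mathbb Eu_i^2=\sum_{i'}\mathbb E(u'_{i'})^2=1.\tag{5}$$
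Then $\big\|\,\|E\|^2\big\|_k\ll k^2\beta$.

*Proof.* Let $y_i$ be at most $M$ independent random vectors in a finite-dimensional Hilbert space, and put $S=\sum y_i\otimes y_i$. The noncommutative Khintchine inequality [10] states that, for self-adjoint $A_i$, random signs and the Schatten norm $S_k$,
$$\Big(\mathbb E\Big\|\sum\pm A_i\Big\|_{S_k}^k\Big)^{1/k}\ll\sqrt k\,\Big\|\Big(\sum A_i^2\Big)^{1/2}\Big\|_{S_k}.$$
Symmetrize and take $A_i=y_i\otimes y_i$. The ranks involved are at most $M\le e^k$, so
$$\big\|\,\|S-\mathbb ES\|\,\big\|_k\ll\sqrt k\,\big\|\max\|y_i\|^2\big\|_k^{1/2}\,\big\|\,\|S\|\,\big\|_k^{1/2}.$$
This gives Rudelson's inequality
$$\big\|\,\|S\|\,\big\|_k\ll\|\mathbb ES\|+k\,\big\|\max\|y_i\|^2\big\|_k.\tag{6}$$

Now let $y_i$ be the rows of $E$. Given $v_i$, the quantity $\|y_i\|^2/\beta$ is a sum of independent variables in $[0,1]$ with total mean at most $1$. Thus $\mathbb E\exp(\|y_i\|^2/\beta)\le e^{e-1}$, and so $\big\|\max\|y_i\|^2\big\|_k\ll k\beta$.

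Given the column labels $(v_{i'})$, the rows are independent. By (6), it remains to bound $\Gamma=\mathbb E(E^TE\mid(v_{i'}))$.

Define independent random vectors
$$x_{i'}=\big(\mathbb E_\sigma E_{ii'}(\cdot,v_{i'},\sigma)\big)_{i\in\mathcal I}\in\bigoplus_{i\in\mathcal I}L^2(v_i).$$
Off the diagonal, $\Gamma$ equals their Gram matrix. By (4), both matrices have diagonal entries in $[0,\beta]$. By (5), $\|\sum\mathbb E\,x_{i'}\otimes x_{i'}\|\le\beta$. A second application of (6) gives $\big\|\,\|\Gamma\|\,\big\|_k\ll k\beta$. ∎

## 5. Proof of Proposition A

### Step 1. Weights

The *type* of a label is the multiset of the numbers $\lceil JL^{10}\log p\rceil$ over its prime factors. It determines the numbers $a(p)$. Light labels have $\exp(O(J^2))$ types. Fix a representative of each such type, and write $\tilde b$ for the representative of the type of $b$. Then $\tilde b/b=1+O(L^{-10})$.

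The count $R(v,v')$ depends only on the two types. Viewed as a count of selections from two multisets, it is defined for any two finite multisets of this kind.

For labels $c,g,b,\sigma$, let $R$ be this count for the multiset union of the types of $c,g$ and the multiset union of the types of $b,\sigma$. Put $w(c,g,b,\sigma)=1/R$ if $(c,b)$ is matched, $g$ and $\sigma$ are light, and $R\ge R_0$. Otherwise put $w=0$. Thus $w$ depends only on the four types, and $0\le w\le1/R_0$.

Let $S$ be the normalized sum in Proposition A. Lemmas 1 and 2 give $S=S'+O(L^{-c_0})$, where
$$S'=\frac1X\sum_{\substack{bs-cr=h\\ cr\in I}}^{*}w(c,v(r),b,v(s))\,\eta^{\omega(b)+\omega(c)}F(r)G(s).$$
Here $b,c$ are labels and $r,s$ are integers. The star means that neither $cr$ nor $bs$ is divisible by $p^2$ for any $p\in\mathcal P$. It excludes only $O(X/z)$ values of $n=cr$. For each $n$, the weights sum to $0$ or $1$.

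### Step 2. Cauchy–Schwarz

Apply Cauchy–Schwarz in $(c,s)$ and use Lemma 3(b). The diagonal contributes $\ll L/T$ to $|S'|^2$.

An off-diagonal term has $b_1s-cr_1=b_2s-cr_2=h$, say with $b_1<b_2$. Since $(c,h)=1$, we have $(c,s)=1$. So $b_2-b_1=jc$ with $1\le j\le3T$. Put $m=b_2r_1$. Then
$$b_1r_2=m+jh,\qquad\eta^{\omega(b_1)+\omega(b_2)}F(r_1)F(r_2)=F(m)F(m+jh).$$
Conversely, the conditions $b_2\mid m$, $b_1\mid m+jh$ and $b_2-b_1=jc$ determine integers $r_1,r_2$ and $s=(cm+hb_2)/(b_1b_2)$ that solve both equations.

We now make three changes:

- We drop the star.
- We replace $v(r_1),v(r_2),v(s)$ by $v(m)/b_2$, $v(m+jh)/b_1$ and the label $\sigma$ of the link.
- In the cutoffs $mc/b_2\in I$ and $(m+jh)c/b_1\in I$, we replace $c,b_1,b_2$ by their representatives.

A term is affected only if one of the six numbers $cr_1,cr_2,b_1s,b_2s,m,m+jh$ is divisible by some $p^2$ with $p\in\mathcal P$, or if some $cr_i$ is within $O(X/L^{10})$ of an endpoint of $I$.

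In a term with nonzero old or new weight, each of these numbers is $O(TX)$ and has at most $2J$ distinct prime factors in $\mathcal P$. So fixing one of them leaves $O(L^3T)$ terms. Hence $O(L^3T(TX/z+X/L^{10}))$ terms are affected.

For $1\le i,i'\le M$ with $1\le j=i'-i\le3T$, define
$$K_{ii'}(x)=\frac{ML^\kappa}{M-j}\sum w(c,v_i/b_2,b_1,\sigma)\,w(c,v_{i'}/b_1,b_2,\sigma)\,1_{(x+ih)\tilde c/\tilde b_2\in I}\,1_{(x+i'h)\tilde c/\tilde b_1\in I},$$
where the sum is over the $j$-links from $v_i$ to $v_{i'}$. Put $K_{ii'}=0$ for all other pairs. Each link contributes at most
$$2L^\kappa R_0^{-2}=2L^{-\theta+20\varepsilon}<1,\tag{7}$$
and contributes nothing unless $\sigma$ is light.

Each pair $(m,j)$ arises from exactly $M-j$ triples $(x,i,i')$. Therefore $|S'|^2\ll L^{O(\varepsilon)}(|\Sigma|+L^{-1})$, where
$$\Sigma=\frac1{MTX}\sum_{|x|\le10TX}\ \sum_{i,i'}F(x+ih)F(x+i'h)K_{ii'}(x).$$

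Split the range of $x$ into $M\exp(O(J^2))$ intervals on which all the cutoffs, for all positions and types, are constant. Intervals shorter than $X^{1/2}$ contribute $X^{-1/2+o(1)}$. In Steps 3 and 4 we fix one of the remaining intervals.

### Step 3. The mean kernel

Let $\bar K_{ii'}(v,v')$ be obtained from the formula for $K_{ii'}$ by averaging each summand over a random label $\sigma$. Group the links according to the tuple $\mathbf t$ of types of $c,b_1,b_2,v/b_2,v'/b_1$. Choose $C_0$ so that there are at most $W^{1/2}L^{-5}$ tuples.

For given $\mathbf t$, let $\mathcal C$ be the set of labels $c$ of the prescribed type, and put $C=\tilde c$. Let $\mathcal D(v)$ be the set of divisors $b_2$ of $v$ for which $b_2$ and $v/b_2$ have the prescribed types. Define $\mathcal D'(v')$ in the same way for $b_1$. These two sets have at most $L$ elements, all of size $\asymp TC$. With $e(y)=e^{2\pi iy}$, put
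$$A_\xi(v)=\sum_{b\in\mathcal D(v)}e(b\xi),\qquad A'_\xi(v')=\sum_{b\in\mathcal D'(v')}e(-b\xi),\qquad\widehat{\mathcal C}(\xi)=\sum_{c\in\mathcal C}e(-c\xi).$$
Then
$$\bar K_{ii'}(v,v')=\sum_{\mathbf t}\gamma_{\mathbf t}(i,i')\int_0^1A_\xi(v)A'_\xi(v')\,\widehat{\mathcal C}((i'-i)\xi)\,d\xi.$$
Here $0\le\gamma_{\mathbf t}\le1$. For fixed $i$, the function $\gamma_{\mathbf t}(i,\cdot)$ is monotone on an interval and vanishes outside it.

Let $K^\sharp$ be the contribution of the major arcs $\|\xi-a/q\|\le W/(MC)$ with $q\le W$. It is real, by symmetry. The major arcs have measure $O(W^3/(MC))$, so
$$|K^\sharp_{ii'}|\le W^4/M.\tag{8}$$

Every other $\xi$ is within $q^{-2}$ of a reduced fraction with denominator $W<q\le MC/W$, by Dirichlet's theorem. For such $\xi$,
$$\sum_{j\le M}|\widehat{\mathcal C}(j\xi)|^2\ll C\sum_{|d|\le2C}\min\Big(M,\frac1{\|d\xi\|}\Big)\ll C\Big(\frac Cq+1\Big)(M+q\log q)\ll\frac{LMC^2}W.$$
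So the matrix $\big(\gamma_{\mathbf t}(i,i')\widehat{\mathcal C}((i'-i)\xi)\big)$ has Hilbert–Schmidt norm $\ll MC\sqrt{L/W}$.

For a function $u$ of a random label $v$, Parseval and Cauchy–Schwarz give
$$\int_0^1|\mathbb E\,u(v)A_\xi(v)|^2d\xi=\sum_b|\mathbb E\,u(v)1_{b\in\mathcal D(v)}|^2\le\sum_b\frac1b\,\mathbb E\,|u(v)|^21_{b\in\mathcal D(v)}\ll\frac L{TC}\,\mathbb E|u|^2.$$
The same holds for $A'_\xi$. Hence the bilinear form in (5), taken with kernel $\bar K-K^\sharp$, is
$$\ll W^{1/2}L^{-5}\cdot MC\sqrt{L/W}\cdot\frac L{TC}\ll L^{-3}.\tag{9}$$

### Step 4. Replacing $K$ by $K^\sharp$

Let $K^1_{ii'}$ equal $K_{ii'}$ when there is exactly one link, and $0$ otherwise. By Lemmas 1 and 3(c), replacing $K$ by $K^1$ changes $\Sigma$ by $O(L^{-8})$.

Put $E=K^1-K^\sharp$. Restrict $E$ to $\mathcal I\times\mathcal I'$, for a partition $\{1,\dots,M\}=\mathcal I\sqcup\mathcal I'$. We check the hypotheses of Lemma 4 in the independent model.

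By (7), (8) and Lemma 3(a),(c), the two sums in (4) are
$$\ll L^{-2\theta+O(\varepsilon)}L^{\kappa-3\delta}L^{-\delta}+W^8/M\ll L^{-\theta+O(\varepsilon)}.$$
The kernel $\mathbb E_\sigma E$ differs from $\bar K-K^\sharp$ only where there are several links. By Lemma 3(c) and Schur's test, this difference contributes $O(L^{-8})$ to (5). Together with (9), this shows that Lemma 4 applies with $\beta=L^{-\theta+O(\varepsilon)}$.

The trace of $(EE^T)^k$ is a sum of at most $M^{2k}$ products. Each product is bounded by $1$ and involves at most $2k$ positions and $2k$ pairs. Apply Lemma 1 to each product. For the average over $x$ in our interval, we obtain
$$\mathbb E_x\|E\|^{2k}\le\mathbb E_x\operatorname{tr}(EE^T)^k\le M\,O(k^2\beta)^k+2M^{2k}z^{-1/2}.$$
The last term is at most $L^{-k}$, because $k\log M\ll L^{2\varepsilon}$. Thus
$$\mathbb E_x\|E\|\ll k\sqrt\beta\ll L^{-\theta/2+O(\varepsilon)}.$$

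A quadratic form with zero diagonal is four times the average of its restrictions to $\mathcal I\times\mathcal I'$ over all partitions. Since $\sum_iF(x+ih)^2\le M$, the kernel $K^1-K^\sharp$ contributes $\ll L^{-\theta/2+O(\varepsilon)}$ to $\Sigma$.

### Step 5. The major arcs

Fix $i$, $\mathbf t$, $c\in\mathcal C$, and $\xi$ on an arc with denominator $q\le W$. Put $\phi(i')=\gamma_{\mathbf t}(i,i')e(-i'c\xi)$, extended by zero. Uniformly in $x$ and in $l\le H$,
$$\sum_{i'}|\phi(i'+lq)-\phi(i')|\ll HW^2.$$
Write $F_1(n)=F(n)A'_\xi(v(n))/L$. Shifting $i'$ by $lq$ and averaging over $l$ gives
$$\Big|\sum_{i'}\phi(i')F_1(x+i'h)\Big|\le\sum_{i'\le M}\Big|\frac1H\sum_{l\le H}F_1(x+i'h+lqh)\Big|+O(HW^2).$$
The sum of the right side over $x$ is $\ll MTX(\mathcal V(F)+HW^2/M)$.

Now sum over $i,\mathbf t,c$ and integrate over $\xi$, as in (8). The contribution of $K^\sharp$ to $\Sigma$ is $\ll W^4\mathcal V(F)+L^{-1}$. Altogether,
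$$|S'|^2\ll L^{-\theta/2+O(\varepsilon)}+W^5\mathcal V(F).$$
This proves Proposition A. ∎

## 6. Proof of Proposition B

Call a quantity *negligible* if it is $O_A(Z^{-A})$ for every fixed $A$. Put $U_1=\exp(\mathscr L^{7/2})$, so that $1/U_1$ is negligible. Note that $\log X=Z^{o(1)}$.

### Step 1. Dirichlet polynomials

Fix $q$ and the function $A$ in the definition of $\mathcal V(F)$. Deleting $\Delta TX$ values of $F$ changes the average by at most $\Delta$. We delete the values at those $m$ with $|m|\le TX/Z$ or $(m,qh)>\exp(\mathscr L^5)$. This costs $O(1/Z)$, since
$$\sum_{d\mid qh,\ d>\exp(\mathscr L^5)}\frac1d\le e^{-\mathscr L^4}\prod_{p\mid qh}(1-p^{-1+1/\mathscr L})^{-1}\ll e^{-\mathscr L^4}\mathscr L^{O(1)}.$$

Split the remaining $m$ by sign, by $d=(m,qh)$, and by the dyadic range $(Y,2Y]$ containing $n=|m|/d$. Here $TX/(Zd)\le Y\ll TX/d$. Multiplication by $d$ does not affect $\mathcal S$ or $v$, and it changes $f$ at most by a fixed sign.

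In this section put $k=qh/d$, and let
$$a_n=F(n)A(v(n))1_{(n,k)=1}1_{Y<n\le2Y},\qquad V=\frac1Y\sum_n\Big|\frac1H\sum_{l\le H}a_{n+lk}\Big|^2.$$
This piece contributes $\ll V^{1/2}Y/(TX)$ to $\mathcal V(F)$. The factors $Y/(TX)$ sum to $O(\sum_{d\mid qh}1/d)=O(\mathscr L)$.

Put $D(\chi,t)=\sum a_n\chi(n)n^{-1-it}$ and $U_0=Y/(Hk)\ge T^{1/3}$. Orthogonality of characters and the usual Parseval bound for short intervals (see the proof of [13, Lemma 14]) give
$$V=\frac1{YH^2k\varphi(k)}\sum_{\chi\bmod k}\int\Big|\sum_{x<n\le x+Hk}a_n\chi(n)\Big|^2dx\ll\frac k{\varphi(k)}\sum_\chi\int|D(\chi,t)|^2\min\Big(1,\frac{U_0^2}{t^2}\Big)dt.$$

We use the mean value theorem [15, Chapter 6]: for $U\ge1$,
$$\sum_{\chi\bmod k}\int_{-U}^U\Big|\sum_{n\le N}b_n\chi(n)n^{-it}\Big|^2dt\ll(kU+N)\sum|b_n|^2.\tag{10}$$
Set $U=Z^2U_0$, so that $kU\le Y/T^{1/4}$. By (10), the range $|t|>U$ contributes $O(Z^{-4})$ to the sum of integrals above.

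Let $\Omega$ be the set of $(\chi,t)$ with $|t|\le U$, excluding those with $\chi=\chi_0$ and $|t|\le U_1$. For $\mathcal E\subset\Omega$, write $\|D\|_{\mathcal E}^2$ for the sum and integral of $|D|^2$ over $\mathcal E$. Since $k/\varphi(k)\ll\mathscr L$, it suffices to prove
$$\|D\|_\Omega^2\ll Z^{-3}\tag{11}$$
and
$$\int_{|t|\le U_1}|D(\chi_0,t)|^2dt\ll\begin{cases}Z^{-3}&\text{in case 1},\\ L^8/\log^2X&\text{in case 2}.\end{cases}\tag{12}$$

Call a sequence *divisor-bounded* if it is $\ll(d_2(n)\log X)^{O(1)}$, where $d_2$ is the divisor function. We use three standard devices.

*Sparse errors.* Suppose that a polynomial has divisor-bounded coefficients supported on $O(\Delta Y)$ integers $n\asymp Y$. By (10) and Cauchy–Schwarz, it has $\|\cdot\|_\Omega^2\ll\Delta^{1/2}(\log X)^{O(1)}$.

*Separation of variables.* Consider a convolution of boundedly many divisor-bounded sequences, restricted to $(Y,2Y]$. It may also carry an interval condition on a subproduct, with endpoints exceeding $e^{\sqrt\tau}$. Split each variable into ranges $(y,(1+Z^{-3B})y]$, and impose the conditions on the endpoints $y$ instead. This changes the coefficients at $O(Z^{-3B}Y)$ integers. So we may remove either or both conditions, at the cost of $Z^{O(B)}$ summands and an error with $\|\cdot\|_\Omega^2\ll Z^{-B}$.

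*Ramaré's identity.* Let $\omega_{\mathcal Q}$ count distinct prime factors in a set $\mathcal Q$. If $n$ has a prime factor in $\mathcal Q$, and no such factor is repeated, then
$$1=\sum_{n=pm,\ p\in\mathcal Q}\frac1{1+\omega_{\mathcal Q}(m)}.$$

### Step 2. The first prime range

Apply Ramaré's identity with the primes in $(e^{\sqrt\tau},T^{1/4}]$, and separate variables. Up to an error of mean square $O(Z^{-3})$, this writes $D$ as a sum of at most $Z^{C}$ products $QR$, with $C$ absolute. Both factors have $1$-bounded coefficients. The factor $Q$ is supported on primes in some $[P,2P]$ with $e^{\sqrt\tau}\le P\le T^{1/4}$, and $R$ is supported on integers $\asymp Y/P$. By (10), $\|R\|_\Omega\ll1$.

Let $\mathcal E\subset\Omega$ be the set where some $|Q|$ exceeds $Z^{-C-2}$. Then $\|D\|^2_{\Omega\setminus\mathcal E}\ll Z^{-3}$.

With $l=\lceil\log Y/\log P\rceil$, inequality (10) gives $\|Q^l\|_\Omega^2\ll2^ll!$. Since $l\ll\log X/\sqrt\tau$, it follows that
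$$\operatorname{meas}\mathcal E\le\exp\big(O(\mathscr L^3\log X/\sqrt\tau)\big)=X^{o(1)}.\tag{13}$$

### Step 3. Three estimates on $\mathcal E$

Put $P_*=X^{1/\mathscr L^4}$. Let $\mathcal J$ denote any subinterval of $[N,2N]$.

First, (ZF) and the explicit formula, truncated at height $X$ around $t$, give
$$\sum_{n\in\mathcal J}\frac{\Lambda(n)\chi(n)}{n^{1+it}}\ll\frac{1_{\chi=\chi_0}}{1+|t|}+e^{-\mathscr L^4}\log^2X\ll\frac1{U_1}\tag{14}$$
on $\Omega$, for $P_*\le N\le X^{3/5}$.

For the other two estimates we use Heath-Brown's bound [3]: for every $\epsilon>0$,
$$L(\tfrac12+it,\chi)\ll_\epsilon(k(1+|t|))^{3/16+\epsilon}.$$
Here $kU\le X^{1+o(1)}$. Perron's formula, truncated at height $\asymp X^{1/10}$, gives on $\Omega$
$$\sum_{n\in\mathcal J}\frac{\chi(n)}{n^{1+it}}\ll\frac{1_{\chi=\chi_0}}{1+|t|}+X^{-1/20}\qquad(X^{0.58}\le N\le X^2).\tag{15}$$

Similarly, for $|t|\le2U$, Mellin inversion gives
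$$\sum_ne^{-n/N}\chi(n)n^{-it}\ll1_{\chi=\chi_0}Ne^{-|t|}+N^{1/2}X^{3/16+o(1)}.$$
Duality, Schur's test and (13) now give the Halász–Montgomery bound
$$\|R\|_{\mathcal E}^2\ll\big(N+N^{1/2}X^{3/16+o(1)}\big)\frac{(\log X)^{O(1)}}N\ll(\log X)^{O(1)}.\tag{16}$$
This holds for every polynomial $R$ with divisor-bounded coefficients on $n\asymp N$, where $X^{0.39}\le N\le X^2$.

### Step 4. The wide last range

Following Menon [14], take the last range to consist of *all* primes above $P_*$. The number of $P_*$-smooth integers up to $2Y$ is $\ll Ye^{-\mathscr L^4/3}$, so these integers give a negligible error.

The function $f$ is a linear combination of at most two completely multiplicative functions, each constant on the primes of each of two intervals. Multiplication by a prime $p>P_*$ does not affect $\mathcal S$ or $v$. Apply Ramaré's identity, and pass from primes to $\Lambda$ by partial summation. Repeated primes and prime powers give negligible sparse errors. So (11) follows from the next claim with $\alpha=1.01$.

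**Claim.** Let $\alpha\le1.01$, let $\mathcal J\subset(P_*,X^\alpha]$ be an interval, and let $g$ be divisor-bounded. The polynomial with coefficients $(\Lambda1_{\mathcal J})*g$, restricted to $(Y,2Y]$, has negligible norm on $\mathcal E$.

For $\alpha\le3/5$, separate variables and apply (14) and (16). The squared norm is $\ll Z^{-B}+Z^{O(B)}U_1^{-2}$ for every $B$, which is negligible.

We now increase $\alpha$ in steps of $1/100$. We may assume that $\mathcal J\subset(X^{3/5},X^\alpha]$. With $y=X^{1/100}$, Vaughan's identity on $\mathcal J$ reads
$$\Lambda=\mu_{\le y}*\log-\mu_{\le y}*\Lambda_{\le y}*1+\Lambda_{>y}*\mu_{>y}*1.$$

In the first two terms, the variable with coefficient $\log$ or $1$ exceeds $X^{0.58}$. Separate variables, apply (15) to that variable, and bound the other factors by $(\log X)^{O(1)}$. By (13), each product has squared norm
$$\ll(\log X)^{O(1)}\big(U_1^{-1}+X^{-1/10+o(1)}\big),$$
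which is negligible.

In the third term, the variable carrying $\Lambda$ lies in $(y,X^{\alpha-1/100}]$. Remove the condition involving $\mathcal J$ by separation of variables, and apply the previous case of the claim. This proves the claim, and hence (11).

### Step 5. The principal character

By Gallagher's lemma [15, Chapter 1] and partial summation, the integral in (12) is
$$\ll\max_{\mathcal J}\Big|\frac{U_1}Y\sum_{n\in\mathcal J}a_n\Big|^2,$$
where $\mathcal J\subset(Y,2Y]$ runs over intervals of length at most $3Y/U_1$.

Ignoring the primes $p>e^L$ that divide $k$ changes the inner sum by $O(Ye^{-L}\log X)$. After this change, $a_n=f(n)b(n)$, where $|b|\le1$ and $b(n)$ depends only on which primes $p\le e^L$ divide $n$.

Write $b=1*b'$. Then $b'$ is supported on squarefree $e^L$-smooth numbers $r$, and $|b'(r)|\le2^{\omega(r)}$. Mertens' theorem and Rankin's trick give
$$\sum_r\frac{|b'(r)|}r\ll L^2,\qquad\sum_{r>\exp(L^2)}\frac{|b'(r)|}r\ll e^{-L}L^{O(1)}.$$
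For these $r$ we have $f(rm)=\pm f(m)$, with a sign depending only on $r$. Therefore
$$\Big|\sum_{n\in\mathcal J}a_n\Big|\le\sum_{r\le\exp(L^2)}|b'(r)|\,\Big|\sum_{m\in\mathcal J/r}f(m)\Big|+O(Ye^{-L/2}).$$

In case 1, the prime number theorem bounds the inner sum by $O((Y/r)\exp(-c_0\sqrt{\log X}))$. This proves (12) in that case.

In case 2, we use Hildebrand's theorem [5]. If $\log x/\log y\ge1$ is bounded and $xy^{-5/12}\le\Delta\le x$, then the number of $y$-smooth integers in $(x,x+\Delta]$ is
$$\Delta\,\rho(\log x/\log y)+O(\Delta/\log x).$$
Here $y=X^{1/u}$ and $\log x=\log X+O(L^2)$, and $\rho$ is Lipschitz. Bounding shorter intervals trivially, we find that the inner sum is $\ll YL^2/(rU_1\log X)$. This proves (12) in case 2 and completes the proof of Proposition B. ∎
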